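\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\cc}[1]{\mathsf{#1}}
\newcommand{\MAEXP}{\mathsf{MA}_{\mathsf{EXP}}}
\newcommand{\AMEXP}{\mathsf{AM}_{\mathsf{EXP}}}
\newcommand{\QCMAEXP}{\mathsf{QCMA}_{\mathsf{EXP}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\proc}[1]{\mathtt{#1}}

\begin{document}

\title{Merlin Can Go First:\\ Near-Maximum Circuit Lower Bounds with a Little Advice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Merlin-Arthur exponential time has been known since 1998 to require superpolynomial circuits. But the lower bound has remained ``half-exponential,'' as has the lower bound for the larger class $\cc{PEXP}$. We show that a subexponential amount of advice raises both bounds essentially to the maximum.

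First, for every $\varepsilon>0$, the class $\MAEXP$ with $2^{n^{\varepsilon}}$ bits of advice contains a language that requires circuits of size $2^{n}/n$. Chen, Li, and Liang proved this for Arthur-Merlin protocols, and Ren and Williams asked whether Merlin-Arthur protocols would do. The same bound follows for $\cc{PEXP}$, which answers a question of Aaronson except for the advice. Both bounds fail relative to an oracle.

Second, with the same advice, $\QCMAEXP$ and $\cc{PEXP}$ require \textit{quantum} circuits of size $\Omega(2^{n}/n)$, which is optimal up to a constant factor. We also obtain an easy witness lemma whose hypothesis is a circuit upper bound of only $2^{n}/n$.

All of these results come from a single-valued Merlin-Arthur protocol for range avoidance. Its main idea is that a hard string is useful whether or not it can replace Arthur's coins. If it cannot, then it lies in a sparse $\cc{NP}$ set, and a short fingerprint identifies it.
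\end{abstract}

\section{Introduction}

Nearly every Boolean function on $n$ bits needs about $2^{n}/n$ gates. How much computational power does it take to name one that does? For four decades the answer stayed close to the one given by Kannan \cite{kannan}, namely the third level of the exponential hierarchy. Smaller classes were known to need superpolynomial circuits, but the proofs all gave out at \textit{half-exponential} size, that is, at functions $h$ for which $h(h(n))$ is about $2^{n}$ \cite{mvw}.

This has begun to change. Chen, Hirahara, and Ren \cite{chr} and Li \cite{li} proved a lower bound of $2^{n}/n$ for symmetric exponential time. Chen, Li, and Liang \cite{cll} proved one for $\AMEXP/2^{n^{\varepsilon}}$, the class of languages with exponential-time Arthur-Merlin protocols and $2^{n^{\varepsilon}}$ bits of advice.\footnote{An earlier lower bound with subexponential advice, for randomized exponential time with an oracle for the minimum circuit size problem, is due to Hirahara, Lu, and Ren \cite{hlr}.} Most recently, Ren and Williams \cite{rw} proved one for $\cc{E}^{\cc{prMA}}/1$, where a deterministic machine makes exponentially many adaptive queries to a promise-$\cc{MA}$ oracle.

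Yet this progress has passed by the two classes that supplied the best-known \textit{nonrelativizing} circuit lower bounds. One is $\MAEXP$, which Buhrman, Fortnow, and Thierauf \cite{bft} showed is not in $\cc{P/poly}$. The other is $\cc{PEXP}$, the exponential-time analogue of $\cc{PP}$. After showing that Vinodchandran's lower bound for $\cc{PP}$ \cite{vinod} does not relativize, and extending it to quantum circuits, Aaronson \cite{aar} asked whether $\cc{PEXP}$ requires circuits of exponential size. The results above say nothing about this question, with advice or without, since neither $\cc{P}^{\cc{NP}}$ nor $\cc{AM}$ is known to lie in $\cc{PP}$. Indeed, both containments fail relative to oracles \cite{beigel,ver}.

\subsection{On $\cc{MA}$, $\cc{PP}$, and Quantum Circuits}

We prove the following for every $\varepsilon>0$.

\begin{enumerate}
\item[(1)] $\MAEXP/2^{n^{\varepsilon}}$ requires circuits of size $2^{n}/n$. The protocol certifies both answers, so the hard language lies in $(\MAEXP\cap\cc{co}\MAEXP)/2^{n^{\varepsilon}}$.

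\item[(2)] $\QCMAEXP/2^{n^{\varepsilon}}$, where the verifier is quantum but the witness and advice are classical, requires quantum circuits of size $\Omega(2^{n}/n)$.

\item[(3)] $\cc{PEXP}/2^{n^{\varepsilon}}$ requires classical circuits of size $2^{n}/n$ and quantum circuits of size $\Omega(2^{n}/n)$.

\item[(4)] If $\cc{NEXP}/2^{n^{\varepsilon}}$ has circuits of size $2^{n}/n$, then every $\cc{NEXP}$ verifier has witnesses of circuit size $2^{n^{\delta}}$, for every $\delta>0$.
\end{enumerate}

Since $\cc{MA}\subseteq\cc{AM}$, result (1) strengthens the lower bound of Chen, Li, and Liang for ordinary circuits, with the same advice. Ren and Williams \cite{rw} asked two questions about that bound: whether Arthur-Merlin can be replaced by Merlin-Arthur, and whether the advice can be removed. We answer the first. Their own theorem is incomparable with ours, since it uses less advice but many protocols in sequence. As for (2) and (3), the smallest standard class that we know to have required exponential-size quantum circuits before now is $\cc{E}^{\cc{PP}}$ \cite{aar}.

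We do \textit{not} remove the advice, so Aaronson's question in its original form is still open. Our bounds also hold only for infinitely many input lengths, as do those of \cite{bft,cll,rw}.

One might therefore wonder whether the advice is doing the work. It is not: relative to Aaronson's oracle, all of $\cc{PEXP}/2^{n^{\varepsilon}}$ has circuits of size $O(2^{n^{\varepsilon}})$ (see Section \ref{MAIN}). So relativizing arguments cannot get more hardness out of these classes than the advice puts in.

\subsection{On Hard Strings and Sparse Sets}

To prove (1), we need a protocol in which Merlin convinces Arthur to output \textit{one particular} hard truth table. Suppose there is no such protocol. Then every string that can be certified with short advice is easy. We turn this into a contradiction in three steps.

In Section \ref{SOURCE} we show that Merlin can at least convince Arthur that \textit{some} string is hard. We try to compress a huge polynomial one bit at a time, using the tree of Goldreich, Goldwasser, and Micali \cite{ggm} as in the work of Je\v{r}\'{a}bek \cite{jerabek} and Korten \cite{korten}. (This tree also underlies \cite{chr,li,rw}.) If compression succeeds, then Merlin can use the result to simulate a brute-force search for a hard string, as in \cite{bft,santhanam}. Otherwise there is a place in the tree where saving one more bit noticeably increases the error. The advice points to that place. Any nearly optimal encoding there must begin with a hard string, and Arthur can test near-optimality by sampling. Unfortunately Merlin may have many encodings to choose from, so we do not yet have a language.

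In Section \ref{AM} we give a protocol that does have a unique output, but in which Arthur tosses coins before Merlin speaks. This step is not new in substance. It is a variant of the commit-and-evaluate protocol of Shaltiel and Umans \cite{su}, which builds on \cite{mv,gst} and which Chen, Li, and Liang used for the same purpose. We prove what we need from scratch, because our version must also work for quantum verifiers.

In Section \ref{MAIN} we let Merlin supply Arthur's coins himself, by extracting them from a hard string $y$. This looks unsound. Derandomizing $\cc{AM}$ calls for hardness against \textit{nondeterministic} circuits, and $y$ is hard only for ordinary ones. But the strings $y$ that let Merlin cheat form a very sparse set, and membership in that set has a witness, namely the cheating itself. So each such $y$ can be certified, with a short fingerprint as advice. By our supposition each such $y$ is therefore easy, and a hard $y$ is safe after all.

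The last step is in the spirit of the easy witness method \cite{ikw,mw}, and the fingerprints come from Sipser \cite{sipser} and Buhrman, Fortnow, and Laplante \cite{bfl}. What we believe to be new is the source of hard strings in the first step, and the use of the third step to bridge the gap between deterministic and nondeterministic hardness.

\subsection{Outlook}

Table \ref{map} shows where matters now stand. The remaining question for $\MAEXP$ and $\cc{PEXP}$ is the advice. Chen, Hu, and Ren \cite{chenhuren} showed that for a natural subclass of Merlin-Arthur exponential time \textit{without} advice, no algebrizing technique can go past half-exponential size. So the advice might be a real dividing line for arithmetization.

\begin{table}[h]
\centering
\begin{tabular}{lllll}
Circuits & Class & Advice & Lower bound & Reference\\ \hline
classical & $\cc{S}_2\cc{E}$ & none & $2^n/n$ & \cite{chr,li}\\
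 & $\cc{E}^{\cc{prMA}}$ & one bit & $\Omega(2^n/n)$ & \cite{rw}\\
 & $\AMEXP$ & $2^{n^\varepsilon}$ & $2^n/n$ & \cite{cll}\\
 & $\MAEXP$, $\cc{PEXP}$ & none & half-exponential & \cite{bft,mvw}\\
 & $\MAEXP$, $\cc{PEXP}$ & $2^{n^\varepsilon}$ & $2^n/n$ & this paper\\ \hline
quantum & $\cc{E}^{\cc{PP}}$ & none & exponential & \cite{aar}\\
 & $\cc{PEXP}$ & none & half-exponential & \cite{aar,yirka}\\
 & $\QCMAEXP$, $\cc{PEXP}$ & $2^{n^\varepsilon}$ & $\Omega(2^n/n)$ & this paper
\end{tabular}
\caption{Circuit lower bounds for some exponential-time classes.}
\label{map}
\end{table}

\section{Certifying a Missing String}\label{SETUP}

Like the recent work cited above, we approach lower bounds through range avoidance. We treat the classical and quantum cases together. Classical circuits have fan-in two. Quantum circuits consist of Hadamard, Toffoli, and NOT gates, and may use ancillas. Logarithms are base $2$.

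\begin{definition}
A \emph{stretcher} is a family $G=(G_n)$ of circuits, constructible in time $2^{O(n)}$, where $G_n$ has $2^n-1$ input bits and $2^n$ output bits. The circuits are either deterministic (the \emph{classical case}) or quantum with measured outputs (the \emph{quantum case}). For $\theta\in\{0.7,0.8,0.9\}$, let
\[
R_n^{\theta}=\left\{z\in\bits^{2^n}:\ \Pr[G_n(w)=z]\geq\theta\text{ for some }w\right\}.
\]
A string $z\in\bits^{2^n}$ is \emph{missing} if $z\notin R_n^{0.9}$.
\end{definition}

We have $R_n^{0.9}\subseteq R_n^{0.8}\subseteq R_n^{0.7}$. Each $w$ contributes at most one string, so even $R_n^{0.7}$ contains at most half of $\bits^{2^n}$. In the classical case all three sets equal the range of $G_n$, and the superscripts can be ignored throughout the paper.

A \textit{program} is a binary string, run on a fixed efficient universal machine that is probabilistic in the classical case and quantum in the quantum case. Its length includes any hardwired data. A program receives a classical \textit{witness} from Merlin, and outputs either a string or the symbol $\bot$ (``reject'').

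\begin{definition}
A program \emph{certifies} a string $z$ if
\begin{enumerate}
\item[(i)] on some witness, it outputs $z$ with probability at least $2/3$, and
\item[(ii)] on every witness, it outputs something other than $z$ or $\bot$ with probability at most $1/3$.
\end{enumerate}
A program with an additional input $x$ certifies a function $f$ if it certifies $f(x)$ for every $x$.
\end{definition}

The error can be made exponentially small by rerunning the program on the same witness and taking the majority output (or $\bot$ if there is no majority). So if we can certify $f$, then with polynomial overhead we can certify anything computed efficiently from values of $f$: Merlin sends one witness for each value.

Our main theorem says that out of four suitably spaced lengths, at least one has a missing string that is cheap to certify.

\begin{theorem}\label{ladder}
For every stretcher $G$ there is a constant $C$ such that the following holds. Let $C\leq n_0\leq n_1\leq n_2$ and $Cn_2\leq n_3\leq 2^{n_0}$, and put
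\[
a_0=C\log n_3,\qquad a_1=2^{Cn_0},\qquad a_2=2^{Cn_1},\qquad a_3=2^{Cn_2}.
\]
Then for some $i\in\{0,1,2,3\}$, a missing string of length $2^{n_i}$ is certified in time $2^{C(n_3+n_1n_2)}$ by a program of length at most $a_i$.
\end{theorem}

Let us first see why this gives the lower bounds. We write $\cc{SIZE}[s]$ and $\cc{BQSIZE}[s]$ for the languages that have classical circuits, or bounded-error quantum circuits, with at most $s(n)$ gates for all large $n$. A language is in $(\MAEXP\cap\cc{co}\MAEXP)/a$ if a single $2^{\operatorname{poly}(n)}$-time verifier, given $a(n)$ bits of advice depending only on $n$, certifies its characteristic function. As usual, nothing is required when the advice is wrong. The $\cc{QCMA}$ version is the same with a quantum verifier.

\begin{theorem}\label{bounds}
There is a constant $c>0$ such that for every $\varepsilon>0$,
\begin{align*}
(\MAEXP\cap\cc{co}\MAEXP)/2^{n^{\varepsilon}}&\not\subseteq\cc{SIZE}[2^n/n],\\
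(\QCMAEXP\cap\cc{co}\QCMAEXP)/2^{n^{\varepsilon}}&\not\subseteq\cc{BQSIZE}[c2^n/n].
\end{align*}
Hence $\cc{PEXP}/2^{n^{\varepsilon}}$ is contained in neither class on the right. With $2^{\varepsilon n}$ bits of advice, all of these bounds hold already for time $2^{O(n^2)}$.
\end{theorem}

\begin{proof}
A circuit with $n$ inputs and $s$ gates has an efficiently decodable description of $(s+1)(\log(n+s)+O(1))$ bits \cite{fm}. (Traverse it depth-first from the output; at most $s+1$ wires lead to an input or an already visited gate, and only those need a name.) For $s=2^n/n$ and large $n$, this is less than $2^n-1$. Let $G_n$ map such a description to its truth table. Then a missing string is the truth table of a function with no circuit of size $2^n/n$.

Similarly, a quantum circuit with $c2^n/n$ gates can be described in fewer than $2^n-1$ bits if $c$ is small enough. Let $G_n$ run the described circuit $O(n)$ times on each input, and output the $2^n$ majority answers. If the circuit computes a function with bounded error, then $G_n$ outputs its truth table with probability at least $0.9$. So again, missing strings are hard.

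Assume $\varepsilon<1$, let $k=\lceil2/\varepsilon\rceil$, and apply Theorem \ref{ladder} with $n_i=n^{k^i}$ for large $n$. Then $a_i\leq2^{n_i^{\varepsilon}}$ for all $i$, and the running time is $2^{O(n^{k^3})}$. So for infinitely many $m$, a hard truth table of length $2^m$ is certified in time $2^{O(m^{k^3})}$ by a program of length at most $2^{m^{\varepsilon}}$. At those lengths, let that program be the advice. At other lengths, use a program that prints zeroes. On input $x$, the verifier runs the program and returns the $x^{th}$ bit of its output, or $\bot$.

The claim about $\cc{PEXP}$ follows by padding, since every promise problem in $\cc{MA}$ or $\cc{QCMA}$ is solved by a $\cc{PP}$ machine \cite{marriott}. For the last sentence of the theorem, take $n_i=\lceil C/\varepsilon\rceil^{i}n$ instead.
\end{proof}

From now on $G$ is fixed. Constants hidden by $O(\cdot)$ depend only on $G$, and in particular not on $C$. We will need two standard tools. The first is a form of error reduction.

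\begin{lemma}\label{shadows}
Let $\ell\geq2q$. From any $y\in\bits^{\ell}$ one can compute, in time $\operatorname{poly}(\ell)$, a list of $q$-bit strings called the \emph{$q$-bit shadows} of $y$, such that the following holds. If $X$ contains at most half of $\bits^q$, then at most $2^{2q}$ strings $y$ have all of their shadows in $X$.
\end{lemma}

\begin{proof}
Guruswami, Umans, and Vadhan \cite{guv} construct a polynomial-time extractor $E:\bits^{\ell}\times\bits^{O(\log\ell)}\to\bits^q$ whose output is $1/4$-close to uniform whenever its first argument has min-entropy at least $2q$ and its second is independent and uniform. Let the shadows of $y$ be the values $E(y,\cdot)$. If more than $2^{2q}$ strings had all their shadows in $X$, then on a uniformly random such string $E$ would land in $X$ with probability $1>1/2+1/4$.
\end{proof}

The second tool is the arithmetization behind $\cc{IP}=\cc{PSPACE}$ \cite{lfkn,shamir,shen}, in the form used by Trevisan and Vadhan \cite{tv}. Let $z_n$ be the lexicographically first missing string of length $2^n$.

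\begin{lemma}\label{tower}
For every $n$ there are a field $\F$ of characteristic $2$ and polynomials $P_0,\ldots,P_K:\F^d\to\F$ of total degree at most $D<|\F|-1$, with the following properties.
\begin{enumerate}
\item[(i)] The numbers $|\F|,d,D,K$ are at most $2^{O(n)}$ and computable in time $2^{O(n)}$, and $d$ is a power of $2$.
\item[(ii)] For $x\in\bits^n$, the $x^{th}$ bit of $z_n$ is $P_K(x,0,\ldots,0)$.
\item[(iii)] There is a randomized $2^{O(n)}$-time procedure $\proc{Check}(i,x)$ that asks for values of $P_0,\ldots,P_{i-1}$. If all answers are correct, then it outputs $P_i(x)$. However the answers are produced, provided they do not depend on coins it has yet to toss, it outputs something other than $P_i(x)$ or $\bot$ with probability at most $1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The output probabilities of $G_n$ can be computed exactly in space $2^{O(n)}$ by summing over paths. Hence so can $z_n$. So in time $2^{O(n)}$ we can write a prenex quantified Boolean formula, with $n$ free variables, whose truth table is $z_n$. Add dummy variables until the total number $d$ of variables is a power of $2$. Let $P_0$ be the usual arithmetization of the quantifier-free part $\varphi$.

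For each quantifier, from the innermost outward, first linearize every variable in turn and then eliminate the quantifier. Each of these operations concerns one variable $x_j$. If $q_0,q_1$ are the restrictions of $P_{t-1}$ to $x_j=0$ and $x_j=1$, then the $t^{th}$ operation defines $P_t$ as one of
\[
(1-x_j)q_0+x_jq_1,\qquad q_0q_1,\qquad 1-(1-q_0)(1-q_1).
\]
No individual degree ever exceeds $\max\{|\varphi|,2\}$, so we can let $D$ be $d$ times that number. Let $|\F|$ be the least power of $2$ that is at least $4(K+1)(D+1)$. This gives (i) and (ii).

$\proc{Check}(0,x)$ evaluates $P_0(x)$ directly. For $i\geq1$, $\proc{Check}(i,x)$ does the following for $t=i,i-1,\ldots,1$. It asks for $P_{t-1}$ at $D+1$ points on the line through $x$ parallel to the axis $x_j$ of the $t^{th}$ operation, and interpolates a univariate polynomial $q$. From $q(0)$ and $q(1)$ it computes a value for $P_t(x)$. If $t=i$, this value is the tentative answer. If $t<i$, the procedure rejects unless the value equals $v$. It then picks $\beta\in\F$ at random, and sets $x_j:=\beta$ and $v:=q(\beta)$. At the end it outputs the tentative answer if $v=P_0(x)$, and rejects otherwise.

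If the value for $P_t(x)$ is wrong, then $q$ is not the true restriction of $P_{t-1}$, so the new $v$ is also wrong except with probability $D/|\F|$. Hence a wrong answer survives with probability at most $KD/|\F|\leq1/4$.
\end{proof}

We call $P_0,\ldots,P_K$ the \textit{tower for $n$}. Given a tower, we put
\[
N=d\log|\F|,\qquad\gamma=\frac{1}{10(D+1)},
\]
and we identify $\F^d$ with $\bits^N$. Fix distinct nonzero $\alpha_0,\ldots,\alpha_D\in\F$, and coefficients $\lambda_a$ such that $q(0)=\sum_a\lambda_aq(\alpha_a)$ for all univariate $q$ of degree at most $D$. For a function $g:\F^e\to\F$ and a direction $h\in\F^e$, let
\[
\Int_h g(x)=\sum_{a=0}^{D}\lambda_a\,g(x+\alpha_ah).
\]
If $g$ has degree at most $D$, then $\Int_hg=g$. Call two functions \textit{close} if they differ on at most a $\gamma$ fraction of points. Since each $x+\alpha_ah$ is uniform when $h$ is,
\begin{equation}\label{smooth}
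g\text{ and }g'\text{ close}\quad\Longrightarrow\quad\Pr_h\left[\Int_hg(x)\neq\Int_hg'(x)\right]\leq\frac1{10}\ \text{ for every }x.
\end{equation}

\section{A Source of Missing Strings}\label{SOURCE}

In this section we let Merlin choose which missing string to present.

\begin{definition}
A \emph{source} for $n$ is a program that accepts or rejects witnesses of the form $(y,\pi)$, where $y\in\bits^{2^n}$. Some witness must be accepted with probability at least $2/3$. Every witness in which $y$ is not missing must be accepted with probability at most $1/3$.
\end{definition}

\begin{lemma}\label{source}
Let $n_0$ be sufficiently large, and let $n_0\leq n_3\leq2^{n_0}$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] The string $z_{n_0}$ is certified in time $2^{O(n_3)}$ by a program of length $O(\log n_3)$.
\item[(b)] There is a source for $n_3$ that has length $2^{O(n_0)}$ and runs in time $2^{O(n_3)}$.
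\end{enumerate}
\end{lemma}

\begin{proof}
We use the tower for $n_0$. Let $L=2^{n_3}$, so that all parameters of the tower are at most $\operatorname{poly}(L)$. Let $\widehat G(w)$ be the bitwise majority of $O(L)$ independent runs of $G_{n_3}(w)$. If $G_{n_3}(w)=y$ with probability at least $0.9$, then $\widehat G(w)=y$ with probability at least $1-2^{-L}$.

For binary strings $u,x$ with $L\leq|u|\leq2L$ and $|x|\leq N$, define the decoder $\proc{Dec}(u,x)$ as follows.
\begin{itemize}
\item If $x$ is empty, output the first $\log|\F|$ bits of $u$, viewed as a field element.
\item Otherwise, if $|u|<2L$, replace the first $L-1$ bits $w$ of $u$ by $\widehat G(w)$, and repeat.
\item Otherwise $|u|=2L$. Keep the left or right half of $u$ according to the first bit of $x$, delete that bit from $x$, and repeat.
\end{itemize}
This takes time $\operatorname{poly}(L)$. For a prefix $p$ with $|p|\leq N$, let
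\[
\err_i(p,u)=\Pr\left[\proc{Dec}(u,x)\neq P_i(px)\right],\qquad e_i(p,\ell)=\min_{|u|=\ell}\err_i(p,u),
\]
where the probability is over $x\in\bits^{N-|p|}$ and any measurements. Directly from the definition,
\begin{equation}\label{split}
e_i(p,L)=0\ \text{ if }|p|=N,\qquad e_i(p,2L)=\frac{e_i(p0,L)+e_i(p1,L)}2\ \text{ if }|p|<N.
\end{equation}
Call $P_i$ \textit{compressible} if $e_i(\varnothing,L)\leq\gamma$, where $\varnothing$ is the empty prefix.

Suppose $P_0,\ldots,P_{i-1}$ are compressible. Then Arthur can evaluate $P_i$ at points of his choice after a single message from Merlin. The message consists of strings $u_0,\ldots,u_{i-1}\in\bits^L$. The procedure $\proc{Val}(i,x)$ runs $\proc{Check}(i,x)$ independently $L$ times. It answers a request for $P_j(x')$ by the most common value of $\Int_h\proc{Dec}(u_j,\cdot)(x')$ over $\operatorname{poly}(L)$ random directions $h$. It outputs $v$ if all $L$ runs output $v$, and $\bot$ otherwise.

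Whatever Merlin sends, $\proc{Val}$ outputs a wrong field element with probability at most $4^{-L}$. If he sends optimal strings $u_j$, then each direction gives the right value with probability at least $1-(D+1)\gamma=0.9$, so $\proc{Val}$ outputs $P_i(x)$ with probability at least $1-2^{-L}$.

If all the $P_i$ are compressible, then we can use $\proc{Val}(K,\cdot)$ to certify $z_{n_0}$. The program needs to know only $n_0$ and $n_3$, so (a) holds.

Otherwise let $P_i$ be the first incompressible polynomial, and drop the subscript $i$ from $\err$ and $e$. Put $\Delta=\gamma/(NL)$. We claim that there are a prefix $p$ with $|p|<N$ and a length $\ell$ with $L<\ell\leq2L$ such that
\begin{equation}\label{jump}
e(p,\ell-1)>e(p,\ell)+\Delta.
\end{equation}
For if not, then $e(p,L)\leq e(p,2L)+\gamma/N$ whenever $|p|<N$. By (\ref{split}) and induction on $N-|p|$, it follows that $e(p,L)\leq\gamma(N-|p|)/N$. But then $P_i$ is compressible.

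The source hardwires $n_0,n_3,i,p,\ell$, and an $O(n_3)$-bit number $\tau$ with $e(p,\ell)\leq\tau\leq e(p,\ell)+\Delta/8$. This takes $2^{O(n_0)}$ bits. Its witness consists of a string $u\in\bits^{\ell}$, whose first $L$ bits are $y$, followed by a message for $\proc{Val}$. Arthur samples $O(1/\Delta^2)$ strings $x$, and compares $\proc{Dec}(u,x)$ with $\proc{Val}(i,px)$ for each. He accepts if $\proc{Val}$ never outputs $\bot$ and the fraction of disagreements is at most $\tau+\Delta/8$. The running time is $\operatorname{poly}(L)$.

For every witness, with probability at least $0.9$, no call to $\proc{Val}$ returns a wrong field element and the fraction of samples with $\proc{Dec}(u,x)\neq P_i(px)$ is within $\Delta/8$ of $\err(p,u)$. So an optimal $u$, together with an honest message for $\proc{Val}$, is accepted with probability at least $2/3$. Also, any $u$ with $\err(p,u)>e(p,\ell)+3\Delta/8$ is rejected with probability at least $0.9$.

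Finally, suppose that $u=yu'$ and that $y$ is not missing. Choose $w$ with $\Pr[G_{n_3}(w)=y]\geq0.9$. The string $wu'$ has length $\ell-1$, and the first step of the decoder turns it into $u$ except with probability $2^{-L}$. So by (\ref{jump}),
\[
\err(p,u)\geq\err(p,wu')-2^{-L}\geq e(p,\ell-1)-2^{-L}>e(p,\ell)+\frac{\Delta}2.
\]
Hence Arthur rejects with probability at least $0.9$, and (b) holds.
\end{proof}

\section{The Protocol in Which Arthur Goes First}\label{AM}

Throughout this section $n_1\leq n_2$, and we use the tower for $n_1$. We will show that if certain strings derived from the tower are never missing, then Merlin can commit himself to the tower's polynomials with a short message. The recursion follows Shaltiel and Umans \cite{su}, with the Nisan-Wigderson construction \cite{nw,trevisan} in the role of their local extractor.

Let $Q=2^{n_2}$ and $\Lambda=4Q/\gamma=2^{O(n_2)}$. Viewing elements of $\F^{\Lambda}$ as binary strings, let
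\[
T^{\theta}=\left\{z\in\F^{\Lambda}:\text{ all $Q$-bit shadows of $z$ lie in }R_{n_2}^{\theta}\right\}.
\]
By Lemma \ref{shadows}, $|T^{0.7}|\leq2^{2Q}$.

Write $d=2^r$, so that $r=O(n_1)$. For $0\leq j\leq r$ let $X_j=\F^{2^j}$, whose elements are strings of $N_j\leq N$ bits. For each $j$, fix sets $I_1,\ldots,I_{\Lambda}\subseteq\{1,\ldots,2N^2\}$ of size $N_j$, any two of which share at most $\log\Lambda$ elements. (Take the graphs, over $N_j$ fixed points, of distinct polynomials of degree at most $\log\Lambda$ over a field of size between $N$ and $2N$.) Given $g:X_j\to\F$ and a \textit{seed} $\sigma\in\bits^{2N^2}$, the \textit{block} of $g$ at $\sigma$ is
\[
\left(g(\sigma|_{I_1}),\ldots,g(\sigma|_{I_{\Lambda}})\right)\in\F^{\Lambda}.
\]

Split the $d$ variables into consecutive groups of $2^j$. A \textit{level-$j$ slice} of $P_i$ is a function $X_j\to\F$ obtained by fixing all the variables outside one group. Call $P_i$ \textit{tame} if every block of every slice of $P_i$ lies in $T^{0.9}$.

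We first observe that, up to small errors, few functions have most of their blocks in $T^{0.7}$.

\begin{lemma}\label{cover}
Let $\kappa=\lceil\log\Lambda\rceil+\Lambda^2\log|\F|$. For each $j$ there is a set $U_j$ of at most $2^{\kappa}$ functions $X_j\to\F$ with the following property. If the block of $g:X_j\to\F$ lies in $T^{0.7}$ for at least a $1-\gamma/2$ fraction of seeds, then $g$ is close to some $u\in U_j$.
\end{lemma}

\begin{proof}
Consider the following way to predict the symbols of a block from left to right. Given a prefix, guess the most common next symbol among the members of $T^{0.7}$ with that prefix, with ties broken in a fixed way. Each mistake at least halves the number of members consistent with what has been seen. So on a member of $T^{0.7}$ there are at most $2Q$ mistakes.

On a random block of $g$, the expected fraction of mistakes is therefore at most $2Q/\Lambda+\gamma/2=\gamma$. Hence we can fix a position $t$, and the bits of $\sigma$ outside $I_t$, so that the prediction at position $t$ is wrong for at most a $\gamma$ fraction of the values $x=\sigma|_{I_t}$. Let $u(x)$ be that prediction. Then $u$ is close to $g$.

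Each earlier symbol now depends on at most $\log\Lambda$ bits of $x$. So $u$ is determined by $t$ together with fewer than $\Lambda$ tables, each of at most $\Lambda$ field elements. Let $U_j$ consist of all the functions obtained from such data.
\end{proof}

We will describe nondeterministic procedures that can guess, reject, and \textit{claim} that a $Q$-bit string is an output of $G_{n_2}$. The procedures do not test their claims. A run is \textit{$\theta$-valid} if it does not reject and every string it claims lies in $R_{n_2}^{\theta}$. Thus $0.9$-valid runs are $0.8$-valid, and $0.8$-valid runs are $0.7$-valid.

\begin{lemma}\label{eval}
There is a nondeterministic procedure $\proc{Eval}_{\rho}(i,x)$ that takes a string $\rho$ of $Q'=2^{O(n_2)}$ coins, runs in time $2^{O(n_1n_2)}$, and has the following properties.
\begin{enumerate}
\item[(i)] If $P_0,\ldots,P_{i-1}$ are tame, then for all $\rho$ and $x$, some $0.9$-valid run outputs $P_i(x)$.
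\item[(ii)] For at least half of all $\rho$, the following holds for all $i$ and $x$: every $0.7$-valid run outputs $P_i(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s=(2\kappa+r+5)/\gamma$ and $b=s^2\log|\F|$. Let $J=2^{O(n_2)}$ be a number to be fixed later. For each level $j<r$, the coins $\rho$ specify three independent uniform lists: a list $S_j$ of $s$ points of $X_j$, a list $H_j$ of $J$ directions in $X_j$, and a list $\Sigma_j$ of $J$ seeds. They also specify a list $\Omega$ of $J$ coin sequences for $\proc{Check}$.

\medskip\noindent\textit{The procedure.} A \textit{level-$0$ commitment} $c$ is a univariate polynomial of degree at most $D$, and $\proc{Open}_0(c,x)$ outputs $c(x)$. At higher levels, a commitment is an $s\times s$ array over $\F$. So there are at most $2^b$ commitments at each level. Given $\proc{Open}_j$, we define three further procedures, each of which rejects if any of its calls does.

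\begin{itemize}
\item $\proc{Fix}_j(c,x)$ computes $\Int_h\proc{Open}_j(c,\cdot)(x)$ for every $h\in H_j$. It outputs the common value if these all agree, and rejects otherwise.

\item $\proc{Read}_j(v,x)$, where $v\in\F^s$, guesses a level-$j$ commitment $c$ and then does the following.
\begin{enumerate}
\item[(1)] For each $\sigma\in\Sigma_j$, it computes the block of $\proc{Open}_j(c,\cdot)$ at $\sigma$, and claims all of the block's $Q$-bit shadows.
\item[(2)] It rejects unless the values of $\proc{Fix}_j(c,\cdot)$ on the list $S_j$ form the vector $v$.
\item[(3)] It computes $\Int_h\proc{Fix}_j(c,\cdot)(x)$ for every $h\in H_j$. It outputs the common value if these all agree, and rejects otherwise.
\end{enumerate}

\item $\proc{Open}_{j+1}(c,(x,x'))$, where $x,x'\in X_j$ and $c$ has rows $c_1,\ldots,c_s$, computes $v_a=\proc{Read}_j(c_a,x')$ for $a=1,\ldots,s$. It then outputs $\proc{Read}_j(v,x)$.
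\end{itemize}

Finally, $\proc{Eval}_{\rho}(i,x)$ guesses level-$r$ commitments $c^{(0)},\ldots,c^{(i-1)}$. It runs $\proc{Check}(i,x)$ once with each coin sequence in $\Omega$, answering requests for $P_t$ by calling $\proc{Open}_r(c^{(t)},\cdot)$. If all $J$ executions output the same field element, then it outputs that element. Otherwise it rejects.

A call to $\proc{Open}_{j+1}$ makes $2^{O(n_2)}$ calls to $\proc{Open}_j$. So the running time is $2^{O((r+1)n_2)}=2^{O(n_1n_2)}$, and $\rho$ has length $2^{O(n_2)}$.

\medskip\noindent\textit{Completeness.} We show by induction on $j$ that every level-$j$ slice $g$ of a tame polynomial has a commitment $c$ such that, for all $x$, some $0.9$-valid run of $\proc{Open}_j(c,x)$ outputs $g(x)$. This is clear for $j=0$.

Assume it for level $j$. If $g$ is a level-$j$ slice and $v=g|_{S_j}$, then $\proc{Read}_j(v,x)$ has a $0.9$-valid run with output $g(x)$. For it can guess the commitment to $g$; its claims then hold by tameness, and its interpolations all return values of $g$ because $g$ has degree at most $D$.

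Now let $g$ be a level-$(j+1)$ slice, and let $c=g|_{S_j\times S_j}$. If $x_a$ is the $a^{th}$ point of $S_j$, then row $c_a$ is the restriction to $S_j$ of the level-$j$ slice $g(x_a,\cdot)$. So we can obtain $v_a=g(x_a,x')$. But then $v$ is the restriction to $S_j$ of the level-$j$ slice $g(\cdot,x')$, so the last call can output $g(x,x')$. This completes the induction. Part (i) follows by taking $j=r$ and using Lemma \ref{tower}.

\medskip\noindent\textit{Soundness.} Call a procedure \textit{single-valued} if, on each input, all of its $0.7$-valid runs have the same output. Certainly $\proc{Open}_0$ is single-valued. Fix the coins for the levels below $j$, and suppose they make $\proc{Open}_j$ single-valued. For each commitment $c$, let $g_c(x)$ be the output of the $0.7$-valid runs of $\proc{Open}_j(c,x)$, or $0$ if there are none. The functions $g_c$ do not depend on $S_j$, $H_j$, or $\Sigma_j$. Also, for $u\in U_j$, let $u^*(x)$ be the most common value of $\Int_hu(x)$ over all $h\in X_j$, with ties broken in a fixed way.

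Consider the following four conditions on the level-$j$ coins.
\begin{enumerate}
\item[(A)] For every $c$: if the blocks of $g_c$ at all $\sigma\in\Sigma_j$ lie in $T^{0.7}$, then $g_c$ is close to some $u\in U_j$.
\item[(B)] For all $c$, $x$, and $\beta\in\F$: if $\Int_hg_c(x)=\beta$ for all $h\in H_j$, then $\Int_hg_c(x)=\beta$ for at least $3/4$ of all $h\in X_j$.
\item[(C)] For all $u,\tilde u\in U_j$: if $u^*$ and $\tilde u^*$ agree on $S_j$, then they are close.
\item[(D)] For all $u,\tilde u\in U_j$ and all $x$: if $u^*$ and $\tilde u^*$ are close, then $\Int_hu^*(x)=\Int_h\tilde u^*(x)$ for some $h\in H_j$.
\end{enumerate}
By the union bound, using Lemma \ref{cover} for (A) and (\ref{smooth}) for (D), these fail with probabilities at most
\[
2^b(1-\gamma/2)^J,\qquad 2^{b+N}|\F|(3/4)^J,\qquad 2^{2\kappa}(1-\gamma)^s,\qquad 2^{2\kappa+N}10^{-J}
\]
respectively. The third is at most $2^{-r-5}$ by our choice of $s$. Since $b$ does not depend on $J$, we can choose $J=2^{O(n_2)}$ so that the other three, and also $(K+1)2^{N+Kb}4^{-J}$, are at most $2^{-r-5}$.

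Assume (A)--(D), and consider a $0.7$-valid run of $\proc{Read}_j(v,x)$ that guesses $c$. All of its calls to $\proc{Open}_j(c,\cdot)$ return values of $g_c$. So by step (1) and (A), $g_c$ is close to some $u\in U_j$. Suppose a call to $\proc{Fix}_j(c,x')$ returns $\beta$. Then by (B) and (\ref{smooth}), we have $\Int_hu(x')=\beta$ for at least a $3/4-1/10>1/2$ fraction of all $h$. Hence $\beta=u^*(x')$. It follows that $v=u^*|_{S_j}$, and that the run's output equals $\Int_hu^*(x)$ for every $h\in H_j$.

A second $0.7$-valid run on the same input yields some $\tilde u\in U_j$ in the same way. Both $u^*$ and $\tilde u^*$ restrict to $v$, so they are close by (C). Hence the two outputs are equal by (D). Thus $\proc{Read}_j$ is single-valued, and therefore so is $\proc{Open}_{j+1}$.

By induction, $\proc{Open}_r$ is single-valued except with probability $4r\cdot2^{-r-5}$. Suppose it is. Then in any $0.7$-valid run of $\proc{Eval}_{\rho}$, the answers given to $\proc{Check}$ come from the functions $g_{c^{(t)}}$, which do not depend on $\Omega$. For fixed $i$, $x$, and commitments, the probability that all $J$ coin sequences lead to a wrong field element is at most $4^{-J}$. There are at most $(K+1)2^{N+Kb}$ such choices. So the conclusion of (ii) fails with probability at most $(4r+1)2^{-r-5}<1/2$.
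\end{proof}

\section{Letting Merlin Go First}\label{MAIN}

We can now prove the main theorem.\medskip

\begin{proof}[Proof of Theorem \ref{ladder}]
Let $C$ be sufficiently large. Every program constructed below will run in time $2^{O(n_3+n_1n_2)}$, which is within the allowed bound. So suppose by way of contradiction that the following holds for each $i\in\{0,1,2,3\}$.

\begin{enumerate}
\item[($\mathcal{H}_i$)] No missing string of length $2^{n_i}$ is certified, within the allowed time, by a program of length at most $a_i$.
\end{enumerate}

By ($\mathcal{H}_0$), case (a) of Lemma \ref{source} is impossible. So there is a source for $n_3$ of length $2^{O(n_0)}$. By repetition we can assume that its error is at most $0.01$. For the rest of the proof, $P_0,\ldots,P_K$ is the tower for $n_1$, and $L=2^{n_3}$. Since $n_3\geq Cn_2$, we have $L\geq2Q'$.

Note that Arthur can test a run of $\proc{Eval}$ that Merlin presents to him. Merlin lists the run's guesses, and attaches a string $w$ to each claimed string $z$. Arthur replays the run, and estimates each $\Pr[G_{n_2}(w)=z]$ to within $0.04$ by sampling. For $\theta\in\{0.8,0.9\}$, the \textit{$\theta$-test} passes if the run does not reject and all estimates are at least $\theta-0.05$. A $\theta$-valid run with suitable attachments passes, while a run that is not $(\theta-0.1)$-valid fails whatever is attached. We take enough samples that the total error probability, over all tests in a program, is at most $0.01$.

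Call $\rho\in\bits^{Q'}$ \textit{$\theta$-ambiguous} if for some $i$ and $x$, $\proc{Eval}_{\rho}(i,x)$ has two $\theta$-valid runs with different outputs. Let
\[
B^{\theta}=\left\{y\in\bits^L:\text{ all $Q'$-bit shadows of $y$ are $\theta$-ambiguous}\right\}.
\]
By Lemma \ref{eval}(ii), at most half of all $\rho$ are $0.7$-ambiguous. So $|B^{0.7}|\leq2^{2Q'}$ by Lemma \ref{shadows}. Also $B^{0.8}\subseteq B^{0.7}$.

\medskip\noindent\textbf{Claim 1.} \textit{No string in $B^{0.8}$ is missing.}\medskip

Fix $y\in B^{0.8}$, and view strings as integers. For each other $y'\in B^{0.7}$, the difference $y-y'$ has fewer than $L$ prime factors. So one of the first $L2^{2Q'}$ primes, call it $p$, divides none of these differences. This prime has $O(Q'+n_3)=2^{O(n_2)}$ bits.

Consider the program that hardwires $n_1,n_2,n_3$, the prime $p$, and the residue of $y$ modulo $p$. Merlin sends a string $y'\in\bits^L$. For each shadow $\rho$ of $y'$, he also sends a pair $(i,x)$ and two runs of $\proc{Eval}_{\rho}(i,x)$ with different outputs. Arthur outputs $y'$ if $y'\equiv y\pmod p$ and all the runs pass the $0.8$-test. Otherwise he rejects.

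Since $y\in B^{0.8}$, Merlin can make Arthur output $y$. Any other $y'$ either has the wrong residue or lies outside $B^{0.7}$. In the latter case one of the runs is not $0.7$-valid, and Arthur rejects with probability at least $0.99$. So the program certifies $y$. Its length is $2^{O(n_2)}\leq a_3$, and Claim 1 follows from ($\mathcal{H}_3$).

\medskip
Next we define a program $\Pi(i,x)$. Merlin sends a witness $(y,\pi)$ for the source, and a value $v\in\F$. For each $Q'$-bit shadow $\rho$ of $y$, he also sends a run of $\proc{Eval}_{\rho}(i,x)$ with output $v$. Arthur outputs $v$ if the source accepts and all the runs pass the $0.9$-test. Otherwise he rejects. The only data hardwired into $\Pi$ are the source and $n_1,n_2,n_3$. So $\Pi$ has length $2^{O(n_0)}$, and it runs in time $2^{O(n_3+n_1n_2)}$ regardless of $i$.

\medskip\noindent\textbf{Claim 2.} \textit{If $P_0,\ldots,P_{i-1}$ are tame, then $\Pi(i,\cdot)$ certifies $P_i$.}\medskip

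An honest Merlin takes any witness that the source accepts with probability at least $0.99$. By Lemma \ref{eval}(i), for every shadow of its $y$ he can supply a $0.9$-valid run with output $P_i(x)$.

Now consider any message from Merlin. If $y$ is not missing, or if some run is not $0.8$-valid, then Arthur rejects with probability at least $0.99$. Otherwise $y\notin B^{0.8}$ by Claim 1, so some shadow $\rho$ of $y$ is not $0.8$-ambiguous. For this $\rho$, Merlin's run is $0.8$-valid and outputs $v$. By Lemma \ref{eval}(i), there is also a $0.8$-valid run that outputs $P_i(x)$. Hence $v=P_i(x)$, which proves Claim 2.

\medskip\noindent\textbf{Claim 3.} \textit{Every $P_i$ is tame.}\medskip

Suppose by induction that $P_0,\ldots,P_{i-1}$ are tame (for $i=0$ there is nothing to suppose). Then $\Pi(i,\cdot)$ certifies $P_i$. Let $z$ be a $Q$-bit shadow of a block of a slice of $P_i$. To specify $z$, it suffices to give $i$, the slice, the seed, and the index of the shadow. This takes $O(N^2+n_2)=2^{O(n_1)}$ bits, where we used $n_2\leq2^{n_0}$. Given that information, $z$ is computable in time $2^{O(n_2)}$ from $\Lambda$ values of $P_i$.

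So $z$ is certified in time $2^{O(n_3+n_1n_2)}$ by a program of length $2^{O(n_1)}\leq a_2$. These bounds do not grow with $i$, since $\Pi$ is one fixed program. By ($\mathcal{H}_2$), we conclude that $z\in R_{n_2}^{0.9}$. Thus every block of every slice of $P_i$ lies in $T^{0.9}$, which proves Claim 3.

\medskip
By Claims 2 and 3, $\Pi(K,\cdot)$ certifies $P_K$. So by Lemma \ref{tower}(ii), the missing string $z_{n_1}$ is certified by a program of length $2^{O(n_0)}\leq a_1$. This contradicts ($\mathcal{H}_1$).
\end{proof}

We add three remarks.

\begin{enumerate}
\item[(1)] Theorem \ref{bounds} does not relativize. Aaronson \cite{aar} gave an oracle relative to which $\cc{PTIME}(2^{O(n)})$ has linear-size circuits. If we regard $2^{n^{\varepsilon}}$ bits of advice as part of the input, then a $\cc{PEXP}$ machine runs in time less than exponential in its input length. Hardwiring the advice, we find that $\cc{PEXP}/2^{n^{\varepsilon}}$ has circuits of size $O(2^{n^{\varepsilon}})$ relative to that oracle. The step of our proof that fails there is Lemma \ref{tower}.

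\item[(2)] The hard lengths are not too far apart. With advice $2^{\varepsilon n}$, there is one between $n$ and $O(n)$ for every large $n$. With advice $2^{n^{\varepsilon}}$, there is one between $n$ and $\operatorname{poly}(n)$. We use this in the next section.

\item[(3)] Theorem \ref{ladder} holds for any stretcher. So it also gives single-valued Merlin-Arthur constructions, in quasipolynomial time with short advice and at infinitely many sizes, of other objects whose construction reduces to range avoidance. Rigid matrices are one example \cite{korten}.
\end{enumerate}

\section{Easy Witnesses at Exponential Size}

One reason to want lower bounds for $\cc{MA}$ rather than $\cc{AM}$ is that ordinary circuit hardness suffices to derandomize $\cc{MA}$. For instance, it is immediate from Theorem \ref{bounds} and padding that if $\cc{PromiseBPP}=\cc{PromiseP}$, then $\cc{NEXP}/2^{n^{\varepsilon}}\not\subseteq\cc{SIZE}[2^n/n]$ for every $\varepsilon>0$.

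The argument of Impagliazzo, Kabanets, and Wigderson \cite{ikw} gives more. By an \textit{$\cc{NEXP}$ verifier} we mean a deterministic machine $V(x,Y)$ that runs in time $2^{\operatorname{poly}(|x|)}$, where the witness $Y$ is a truth table on $\operatorname{poly}(|x|)$ variables.

\begin{corollary}
Suppose $\cc{NEXP}/2^{n^{\varepsilon}}\subseteq\cc{SIZE}[2^n/n]$ for some $\varepsilon>0$. Let $V$ be an $\cc{NEXP}$ verifier and let $\delta>0$. Then every sufficiently long $x$ that has a witness has one of circuit complexity at most $2^{|x|^{\delta}}$.
\end{corollary}

\begin{proof}
We use the generator of Umans \cite{umans}. There is a constant $g$ such that, from any truth table $Y$ of circuit complexity at least $t^g$, one can compute in time $\operatorname{poly}(|Y|)$ a list of strings that fools circuits of size $t$ with error at most $1/t$.

Suppose that infinitely many $x$ have witnesses, but only ones of complexity greater than $2^{|x|^{\delta}}$. Assume $\varepsilon<1$ and let $k=\lceil4/\varepsilon\rceil$. Given a long such $x$, let $n=\lfloor|x|^{\delta/(2k^3)}\rfloor$. By the proof of Theorem \ref{bounds}, there is an $m$ with $n\leq m\leq n^{k^3}$ such that some truth table $z$ of length $2^m$ and complexity greater than $2^m/m$ is certified by a program of length at most $2^{m^{\varepsilon/2}}$ in time $2^{O(n^{k^3})}$. Once Merlin's message is fixed, the event that this program outputs a string with a $1$ in a given position is decided by a circuit of size $t=2^{O(n^{k^3})}$ in Arthur's coins. For long $x$ we have $t^g\leq2^{|x|^{\delta}}$.

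Give the program and $x$ as advice for length $m$, choosing one $x$ for each length that arises. Since $|x|\leq\operatorname{poly}(m)$, the advice has at most $2^{m^{\varepsilon}}$ bits. On input $j\in\bits^m$, a nondeterministic machine guesses $Y$ and checks that $V(x,Y)$ accepts. It then guesses Merlin's message, and accepts if most of the strings generated from $Y$ make the program output a string whose $j^{th}$ bit is $1$. This takes time $2^{\operatorname{poly}(m)}$, and some path accepts exactly when the $j^{th}$ bit of $z$ is $1$. Letting the machine reject at all other lengths, we contradict the hypothesis.
\end{proof}

\section{Open Problems}

The obvious problem is to remove the advice, even just for $\cc{PEXP}$. Our proof spends it in three places: to locate the jump (\ref{jump}), to name a block, and to fingerprint a string. Can a $\cc{PP}$ machine find any of these by itself? Or does the algebrization barrier of \cite{chenhuren} extend all the way to $\cc{PEXP}$?

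We mention three other problems.

\begin{itemize}
\item Does $\cc{PEXP}/2^{n^{\varepsilon}}$ require exponential-size quantum circuits even when the circuits receive \textit{quantum} advice? The half-exponential bound does hold in that setting \cite{aar,yirka}. Our decoder feeds the output of $G$ back into $G$, and we do not know how to do that when the input to $G$ is a quantum state.

\item Can any of our bounds be proved for all large input lengths? Theorem \ref{ladder} gives no control over which of its four lengths succeeds.

\item Chen, Li, and Liang \cite{cll} construct a canonical member of any dense $\cc{coAM}$ property, whereas we need the complement of the property to be the range of a stretcher. Is there a Merlin-Arthur construction with short advice for every dense $\cc{coNP}$ property?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{aar} S.~Aaronson. Oracles are subtle but not malicious. In {\em Proc. IEEE Conference on Computational Complexity}, 2006. arXiv:cs/0504048.

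\bibitem{beigel} R.~Beigel. Perceptrons, PP, and the polynomial hierarchy. {\em Computational Complexity}, 4:339--349, 1994.

\bibitem{bfl} H.~Buhrman, L.~Fortnow, and S.~Laplante. Resource-bounded Kolmogorov complexity revisited. {\em SIAM J. Comput.}, 31(3):887--905, 2002.

\bibitem{bft} H.~Buhrman, L.~Fortnow, and T.~Thierauf. Nonrelativizing separations. In {\em Proc. IEEE Conference on Computational Complexity}, pages 8--12, 1998.

\bibitem{chr} L.~Chen, S.~Hirahara, and H.~Ren. Symmetric exponential time requires near-maximum circuit size. In {\em Proc. ACM STOC}, 2024. arXiv:2309.12912.

\bibitem{chenhuren} L.~Chen, Y.~Hu, and H.~Ren. New algebrization barriers to circuit lower bounds via communication complexity of Missing-String. arXiv:2511.14038, 2025.

\bibitem{cll} L.~Chen, J.~Li, and J.~Liang. Maximum circuit lower bounds for exponential-time Arthur Merlin. In {\em Proc. ACM STOC}, pages 1348--1358, 2025. ECCC TR24-182.

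\bibitem{fm} G.~S. Frandsen and P.~B. Miltersen. Reviewing bounds on the circuit size of the hardest functions. {\em Inform. Proc. Lett.}, 95(2):354--357, 2005.

\bibitem{ggm} O.~Goldreich, S.~Goldwasser, and S.~Micali. How to construct random functions. {\em J. ACM}, 33(4):792--807, 1986.

\bibitem{guv} V.~Guruswami, C.~Umans, and S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh-Vardy codes. {\em J. ACM}, 56(4), 2009.

\bibitem{gst} D.~Gutfreund, R.~Shaltiel, and A.~Ta-Shma. Uniform hardness versus randomness tradeoffs for Arthur-Merlin games. {\em Computational Complexity}, 12:85--130, 2003.

\bibitem{hlr} S.~Hirahara, Z.~Lu, and H.~Ren. Bounded relativization. In {\em Proc. Computational Complexity Conference}, 2023.

\bibitem{ikw} R.~Impagliazzo, V.~Kabanets, and A.~Wigderson. In search of an easy witness: exponential time vs. probabilistic polynomial time. {\em J. Comput. Sys. Sci.}, 65(4):672--694, 2002.

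\bibitem{jerabek} E.~Je\v{r}\'{a}bek. Dual weak pigeonhole principle, Boolean complexity, and derandomization. {\em Ann. Pure Appl. Logic}, 129:1--37, 2004.

\bibitem{kannan} R.~Kannan. Circuit-size lower bounds and non-reducibility to sparse sets. {\em Information and Control}, 55:40--56, 1982.

\bibitem{korten} O.~Korten. The hardest explicit construction. In {\em Proc. IEEE FOCS}, 2021.

\bibitem{li} Z.~Li. Symmetric exponential time requires near-maximum circuit size: simplified, truly uniform. In {\em Proc. ACM STOC}, 2024.

\bibitem{lfkn} C.~Lund, L.~Fortnow, H.~Karloff, and N.~Nisan. Algebraic methods for interactive proof systems. {\em J. ACM}, 39(4):859--868, 1992.

\bibitem{marriott} C.~Marriott and J.~Watrous. Quantum Arthur-Merlin games. {\em Computational Complexity}, 14(2):122--152, 2005.

\bibitem{mv} P.~B. Miltersen and N.~V. Vinodchandran. Derandomizing Arthur-Merlin games using hitting sets. {\em Computational Complexity}, 14(3):256--279, 2005.

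\bibitem{mvw} P.~B. Miltersen, N.~V. Vinodchandran, and O.~Watanabe. Super-polynomial versus half-exponential circuit size in the exponential hierarchy. In {\em COCOON}, pages 210--220, 1999.

\bibitem{mw} C.~D. Murray and R.~Williams. Circuit lower bounds for nondeterministic quasi-polytime: an easy witness lemma for NP and NQP. In {\em Proc. ACM STOC}, 2018.

\bibitem{nw} N.~Nisan and A.~Wigderson. Hardness vs randomness. {\em J. Comput. Sys. Sci.}, 49(2):149--167, 1994.

\bibitem{rw} H.~Ren and R.~Williams. Near-maximum circuit lower bounds for exponential time with Merlin-Arthur queries. arXiv:2607.09963, 2026.

\bibitem{santhanam} R.~Santhanam. Circuit lower bounds for Merlin-Arthur classes. {\em SIAM J. Comput.}, 39(3):1038--1061, 2009.

\bibitem{su} R.~Shaltiel and C.~Umans. Low-end uniform hardness versus randomness tradeoffs for AM. {\em SIAM J. Comput.}, 39(3):1006--1037, 2009.

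\bibitem{shamir} A.~Shamir. IP=PSPACE. {\em J. ACM}, 39(4):869--877, 1992.

\bibitem{shen} A.~Shen. IP=PSPACE: simplified proof. {\em J. ACM}, 39(4):878--880, 1992.

\bibitem{sipser} M.~Sipser. A complexity theoretic approach to randomness. In {\em Proc. ACM STOC}, pages 330--335, 1983.

\bibitem{trevisan} L.~Trevisan. Extractors and pseudorandom generators. {\em J. ACM}, 48(4):860--879, 2001.

\bibitem{tv} L.~Trevisan and S.~Vadhan. Pseudorandomness and average-case complexity via uniform reductions. {\em Computational Complexity}, 16(4):331--364, 2007.

\bibitem{umans} C.~Umans. Pseudo-random generators for all hardnesses. {\em J. Comput. Sys. Sci.}, 67(2):419--440, 2003.

\bibitem{ver} N.~K. Vereshchagin. On the power of PP. In {\em Proc. IEEE Structure in Complexity Theory}, pages 138--143, 1992.

\bibitem{vinod} N.~V. Vinodchandran. A note on the circuit complexity of PP. {\em Theoretical Comput. Sci.}, 347:415--418, 2005.

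\bibitem{yirka} J.~Yirka. Even quantum advice is unlikely to solve PP. arXiv:2403.09994, 2024.

\end{thebibliography}

\end{document}
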